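\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\def\eps{\varepsilon}
\def\D{\mathbf D}
\def\E{\mathbb E}
\def\PP{\mathbb P}

\begin{document}

\title{An exact rainbow Bollob\'as--Eldridge--Catlin theorem for graph and digraph systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D_1,\dots,D_m$ be digraphs on a common set of $n$ vertices. A copy of an oriented graph with $m$ arcs is rainbow if it takes one arc from each $D_i$. We prove that, for fixed $\Delta\ge2$ and large $n$, minimum semi-degree $(\Delta n-1)/(\Delta+1)$ in each $D_i$ forces a rainbow copy of \emph{every} $n$-vertex oriented graph with $m$ arcs and maximum degree at most $\Delta$. The bound is best possible for every large $n$. In particular:
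\begin{enumerate}
\item the Bollob\'as--Eldridge--Catlin bound holds in graph systems, with no error term and no separability assumption on the spanning graph;
\item for each fixed clique size and large $n$, the rainbow Hajnal--Szemer\'edi conjecture of Cheng, Han, Wang and Wang holds, and so does its analogue for arbitrary tournaments.
\end{enumerate}
If a positive proportion of the vertices of the spanning graph lie in no clique of order $\Delta+1$, then the color of every arc can be prescribed, even under a degree condition that is weaker by a linear term. The proofs use neither the regularity lemma nor the blow-up lemma.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Rainbow Dirac-type problems}
A degree condition that forces a spanning subgraph in one host graph often forces the same subgraph when each edge has to come from a different host. Our digraphs have no loops but may have pairs of opposite arcs. An \emph{oriented graph} has no such pairs, and its degrees are those of the underlying graph. The minimum semi-degree $\delta^0(D)$ is the least in-degree or out-degree in $D$.

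\begin{definition}
A digraph system $\D=\{D_1,\dots,D_m\}$ is a list of digraphs, possibly with repetitions, on one vertex set $V$. The indices are called colors. An oriented graph on $V$ is rainbow if its arcs can be given distinct colors so that each arc of color $c$ lies in $D_c$. Graph systems are defined in the same way.
\end{definition}

Joos and Kim \cite{JK} proved that minimum degree $n/2$ in each color forces a rainbow Hamilton cycle, as conjectured by Aharoni \cite{ADGMS}, and a rainbow perfect matching when $n$ is even. For larger cliques, the starting point is the following theorem.

\begin{theorem}[Hajnal--Szemer\'edi \cite{HS}]\label{HS}
Every graph of maximum degree less than $t$ has a proper $t$-coloring whose class sizes differ by at most one.
\end{theorem}

Applied to the complement, it gives a $K_t$-factor in every $n$-vertex graph with $t\mid n$ and minimum degree at least $(1-1/t)n$. Cheng, Han, Wang and Wang \cite{CHWW} proved the rainbow version with an additional $\eps n$ in the degree, also for tournaments in digraph systems. They asked for the exact statement.

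\begin{conjecture}[\cite{CHWW}]\label{conj}
If $t\mid n$, then any $\frac nt\binom t2$ graphs on the same $n$ vertices, each of minimum degree at least $(1-1/t)n$, contain a rainbow $K_t$-factor.
\end{conjecture}

Bollob\'as and Eldridge \cite{BE} and Catlin \cite{Ca} conjectured that clique factors are the hardest graphs of their maximum degree to embed: minimum degree $((t-1)n-1)/t$ should force every $n$-vertex graph of maximum degree at most $t-1$. For fixed $t$ and large $n$, this was proved only recently, by Kim and Liu \cite{KL} and by Lin and Yang \cite{LY}.

\subsection{Our results}
We show that this bound remains valid, exactly, when both colors and orientations are imposed.

\begin{theorem}\label{main}
For every $t\ge3$ there is $n_0$ such that the following holds for $n\ge n_0$. Let $H$ be an oriented graph with $n$ vertices, $m$ arcs and maximum degree at most $t-1$. If $\D=\{D_1,\dots,D_m\}$ is an $n$-vertex digraph system with
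\[
\delta^0(D_c)\ge\frac{(t-1)n-1}{t}\qquad\text{for every }c\in[m],
\]
then $\D$ contains a rainbow copy of $H$.
\end{theorem}

With $s=\lfloor (n+1)/t\rfloor$, the condition says that $\delta^0(D_c)\ge n-s$. It cannot be relaxed for any large $n$. Indeed, the complete $t$-partite graph on $n$ vertices with $t-1$ parts of size $s+1$ has minimum degree $n-s-1$, and its last part is too small for it to contain $\lfloor n/t\rfloor$ disjoint copies of $K_t$.

Replacing each edge of a host graph by two opposite arcs gives the undirected case.

\begin{corollary}\label{cor}
Let $t\ge3$ and let $n$ be sufficiently large.
\begin{enumerate}[\rm(1)]
\item If $H$ is an $n$-vertex graph with $\Delta(H)\le t-1$, then any $e(H)$ graphs on the same $n$ vertices, each of minimum degree at least $((t-1)n-1)/t$, contain a rainbow copy of $H$.
\item If $t\mid n$, then any $\frac nt\binom t2$ digraphs on the same $n$ vertices, each of minimum semi-degree at least $(1-1/t)n$, contain a rainbow copy of every disjoint union of $n/t$ tournaments of order $t$.
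\end{enumerate}
\end{corollary}

Each part contains Conjecture~\ref{conj} for $t\ge3$ and $n\ge n_0(t)$, and part (2) removes the error term from the semi-degree theorem of \cite{CHWW}. We do not settle the conjecture for smaller $n$.

Unless $H$ is close to a clique factor, we may even choose which color goes on which arc.

\begin{theorem}\label{pattern}
For every $t\ge3$ and $\eta>0$ there are $\eps>0$ and $n_0$ such that the following holds for $n\ge n_0$. Let $H$ be an $n$-vertex oriented graph of maximum degree at most $t-1$ in which at least $\eta n$ vertices lie in no tournament of order $t$. For each arc $e$ of $H$, let $D_e$ be a digraph on a common $n$-set $V$ with $\delta^0(D_e)\ge(1-1/t-\eps)n$. Then some bijection $V(H)\to V$ maps every arc $e$ to an arc of $D_e$.
\end{theorem}

For clique factors this conclusion can fail even with $\eps=0$; see Section~\ref{remarks}.

\medskip
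\noindent\textbf{Related work.}
Before \cite{KL,LY}, the uncolored undirected case of Theorem~\ref{main} was known for $t=3$, by Aigner and Brandt \cite{AB}, and for $t=4$, by Csaba, Shokoufandeh and Szemer\'edi \cite{CSS}. Treglown \cite{Tr} proved the uncolored result for factors of a fixed tournament. Asymptotic rainbow thresholds were found for $F$-factors and trees by Montgomery, M\"uyesser and Pehova \cite{MMP}, for powers of Hamilton cycles by Gupta, Hamann, M\"uyesser, Parczyk and Sgueglia \cite{GHMPS}, and for graphs of small bandwidth by Chakraborti, Im, Kim and Liu \cite{CIKL}. These results, like the transversal blow-up lemma of Cheng and Staden \cite{CS}, concern graphs that fall into small pieces when few vertices are deleted. In our theorems $H$ may be an expander. The problem of prescribing the colors was raised by Bowtell, Morris, Pehova and Staden \cite{BMPS}, who solved it asymptotically for Hamilton cycles.

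\section{Proof ideas and a general stability theorem}

We use the absorption method of R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS}, with a notion of reachability in the spirit of Lo and Markstr\"om \cite{LM}. Since $H$ need not split into pieces, we keep all of $H$ mapped into $V$ and give up injectivity until the last step. The absorbers turn a homomorphism that misses few vertices into a bijective one.

To find such a homomorphism, we run a weighted random greedy process and choose the weights by Brouwer's fixed point theorem. Lin and Yang \cite{LY} use this device on the reduced graph of a regular partition, and they also use induced paths of length two in $H$ to gain room. Their gain comes from giving two vertices of $H$ the same image, which need not help when the arcs have different colors. We instead put weights on the vertices of $V$ themselves and show that, if the process fails, then the heaviest vertices form a rigid obstruction. This leaves three configurations, which we treat using the exact degree condition.

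\subsection{A general stability theorem}
We call the vertices of $H$ \emph{positions}, and keep the word \emph{vertex} for elements of $V$. A triple $(c,u,v)$ is \emph{forbidden} if $uv\notin D_c$. Let $F_c^+(v)$ and $F_c^-(v)$ be the complements of the out-neighborhood and in-neighborhood of $v$ in $D_c$. Both sets contain $v$.

A \emph{pattern} is an injection from the arcs of $H$ to the colors. Given a pattern, a \emph{homomorphism} is a map from positions to vertices that sends each arc into the digraph of its color. A \emph{copy} is an injective homomorphism.

To avoid long hierarchies of constants, we work with sequences of instances in which $n\to\infty$. Estimates stated for every vertex or color are uniform. A set is \emph{linear} if it has size $\Omega(n)$. We write $A\approx B$ if $|A\triangle B|=o(n)$, and \emph{almost all} means all but a proportion $o(1)$.

\begin{definition}
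Let $r\ge2$. An $r$-sequence is a sequence of pairs $(H,\D)$ with $|V(H)|=|V|=n$, $\Delta(H)\le r-1$, $e(H)\le m=O(n)$ and $|F_c^\pm(v)|\le n/r+o(n)$ for all $c,v$. A clique is a component of $H$ that is a tournament of order $r$. The sequence is patterned if $\Omega(n)$ positions lie in no clique and a pattern $\chi$ is prescribed. It has factor type if almost all positions lie in cliques.
\end{definition}

\begin{definition}\label{extremal}
An $r$-sequence of factor type is extremal if one of the following holds.
\begin{enumerate}[\rm(E1)]
\item There is a hole, that is, a set $A$ of size $n/r+o(n)$ such that almost all triples in $[m]\times A\times A$ are forbidden.
\item We have $r=2$, and $V$ has a partition into sets $A_0,A_1$ of size $n/2+o(n)$ such that almost every color is even or odd. Up to $o(n^2)$ exceptions, an even color forbids exactly the pairs with ends in different sets, and an odd color forbids exactly the pairs with ends in the same set.
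\item We have $r=3$, almost all positions lie in cyclic triangles, and $V$ has a partition into sets $A_i$, $i\in\mathbb Z_3$, of size $n/3+o(n)$ such that almost all triples in $[m]\times A_i\times A_{i+1}$ are forbidden for each $i$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{general}
Let $r\ge2$.
\begin{enumerate}[\rm(i)]
\item In a patterned $r$-sequence, $\D$ contains a copy of $H$ with pattern $\chi$ for all large $n$.
\item In an $r$-sequence of factor type with no extremal subsequence, $\D$ contains a rainbow copy of $H$ for all large $n$.
\end{enumerate}
\end{theorem}

We prove the two parts together. In a patterned sequence, every pattern is understood to be $\chi$, and giving some arcs \emph{random colors} just means using $\chi$. In a sequence of factor type, random colors are independent and uniform.

\section{Notation and preliminaries}

Suppose that positions $x,y$ are joined by an arc of color $c$. We write $F_{xy}(v)$ for $F_c^+(v)$ if the arc leaves $x$, and for $F_c^-(v)$ otherwise. Thus $w\in F_{xy}(v)$ if and only if $v\in F_{yx}(w)$. Given a partial homomorphism $\varphi$, the \emph{candidates} for $y$ are the vertices outside $F_{xy}(\varphi(x))$ for all neighbors $x$ of $y$ that already have an image. In an $r$-sequence, each such constraint excludes at most $n/r+o(n)$ vertices. Hence $r-1$ constraints leave at least $n/r-o(n)$ candidates, and this is what justifies our greedy choices. A \emph{partial copy} on a set $P$ of positions is a pattern on $H[P]$ together with a copy of $H[P]$. We omit rounding where it does not matter.

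We use the bounded differences inequality in the following form; see \cite{Mc}.

\begin{lemma}\label{conc}
Let $Y$ be a function of $N$ random values, each of which is either an independent choice or a value of one uniformly random injection. Suppose that changing one value, or exchanging two values of the injection, changes $Y$ by at most $a$. Then $\PP[|Y-\E Y|\ge z]\le2\exp(-z^2/(2a^2N))$.
\end{lemma}

The next two lemmas are proved in the appendix. The first says that a local random process which covers each vertex once on average has an outcome that is almost injective.

\begin{lemma}[Rounding Lemma]\label{round}
Let $K\in\mathbb N$ and $0<\rho<1$, and let $n$ be sufficiently large. Let $|V|=n$, let $W\subseteq V$, and let $X$ be an ordered set with $|X|=|W|$. Suppose that $\varphi:X\to V$ is generated in this order, where $\varphi(x)$ is drawn from a distribution $p_x$ that depends only on the images of certain earlier elements, the parents of $x$. Assume that always $p_x(v)\le K/n$, and that each element has at most $K$ ancestors and at most $K$ descendants. If $\lambda(v)=\E|\varphi^{-1}(v)|$ satisfies
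\[
\sum_{v\in V}|\lambda(v)-\mathbf 1_W(v)|\le\rho n,
\]
then some outcome of positive probability has $|W\setminus\varphi(X)|\le3\rho n$.
\end{lemma}

The second completes an embedding when almost nothing is forbidden.

\begin{lemma}[Extension Lemma]\label{ext}
Consider a partial copy of an oriented graph of bounded degree in an $n$-vertex digraph system. Let $X$ be a linear independent set of unembedded positions, let $W$ be a set of $|X|$ unused vertices, and let $W'$ be the set of images of the embedded neighbors of $X$. Let $\mathcal C$ be a set of $\Theta(n)$ unused colors, at least as many as there are arcs between $X$ and the embedded positions. Call $(c,w,w')\in\mathcal C\times W\times W'$ bad if $ww'$ or $w'w$ is missing from $D_c$. If every element of $\mathcal C\cup W\cup W'$ lies in $o(n^2)$ bad triples, then for large $n$ the partial copy extends by mapping $X$ onto $W$ and using colors from $\mathcal C$.
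\end{lemma}

\section{Rainbow absorption}

\subsection{The absorption lemma}
Consider an $r$-sequence that is patterned or has factor type. A \emph{link} consists of a position $x$, called its \emph{center}, colors on the arcs inside $N(x)\cup\{x\}$, and a map $N(x)\to V$. A vertex $v$ \emph{fits} the link if sending $x$ to $v$ gives a homomorphism on $N(x)\cup\{x\}$. A \emph{random link} has a uniform center, random colors and a uniform map. Let $\kappa(u,v)$ be the probability that both $u$ and $v$ fit a random link.

\begin{definition}
The sequence is linked if no subsequence has a partition of $V$ into linear sets $Z,Z'$ with $\sum_{u\in Z,\,v\in Z'}\kappa(u,v)=o(n^2)$.
\end{definition}

\begin{claim}\label{patlinked}
Every patterned $r$-sequence is linked.
\end{claim}

\begin{proof}
Let $x$ lie in no clique. Then $x$ has degree at most $r-2$ or has two non-adjacent neighbors. In either case we can order $N(x)$ so that each position has at most $r-3$ earlier neighbors in $N(x)$. Requiring that two given vertices $u,v$ both fit adds two constraints at each position, making at most $r-1$. Hence $\kappa(u,v)=\Omega(1)$ for all $u,v$.
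\end{proof}

\begin{lemma}[Absorption Lemma]\label{absorb}
For every linked sequence and every $\alpha>0$ there is $\rho>0$ such that, for large $n$, there is a partial copy $\psi$ on at most $\alpha n$ positions with the following property. If $\psi$ extends to a pattern and a homomorphism of $H$ missing at most $\rho n$ vertices, then there is a copy of $H$ with that pattern.
\end{lemma}

\begin{proof}
Put $\gamma=(2r)^{-r}/2$, and fix $u\in V$. By greedy choice, $u$ fits a random link with probability at least $(2r)^{1-r}$, and then at least $n/2r$ vertices fit it. So $\sum_v\kappa(u,v)\ge2\gamma n$, and the set $Z=\{v:\kappa(u,v)\ge\gamma\}$ has at least $\gamma n$ elements.

Since the sequence is linked, there is $\zeta>0$ such that, for large $n$, the sum of $\kappa$ across any partition into two sets of size at least $\gamma n$ is at least $2\zeta n^2$. So while $|Z|\le(1-\gamma)n$, at least $\zeta n$ vertices $v\notin Z$ satisfy $\sum_{w\in Z}\kappa(w,v)\ge\zeta n$, and we add them to $Z$. This stops after fewer than $q=\lceil1/\zeta\rceil+1$ rounds. By induction on the rounds, every $v$ in the final set satisfies
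\begin{equation}\label{walks}
\sum_{\ell=1}^{q}n^{1-\ell}\sum_{v_1,\dots,v_{\ell-1}}\kappa(u,v_1)\kappa(v_1,v_2)\cdots\kappa(v_{\ell-1},v)\ge\gamma\zeta^q .
\end{equation}

A \emph{gadget} is a sequence of $q$ links $L_i$ and $q$ vertices $v_i$. It is \emph{valid} if $v_i$ fits $L_i$ for all $i$. Let $C$ be the complement of a union of at most $r-1$ sets $F_c^\pm(v)$. There are $n^{O(1)}$ such sets $C$, and each contains at least $\gamma n$ vertices satisfying \eqref{walks}. Put $v_0=u$. A valid gadget \emph{absorbs} $(u,C)$ if, for some $\ell\in[q]$, we have $v_\ell\in C$ and $v_{i-1}$ fits $L_i$ for all $i\le\ell$. By \eqref{walks}, a gadget made of independent random links and vertices absorbs $(u,C)$ with probability at least some constant $\beta>0$.

Take $\alpha'$ sufficiently small and sample $\alpha'n$ gadgets independently. By Lemma~\ref{conc}, with high probability every pair $(u,C)$ is absorbed by at least $\beta\alpha'n/2$ of them. A \emph{clash} is a repeated vertex, a repeated color, or a pair of centers at distance at most $3$ in $H$. The expected number of clashes is $O(\alpha'^2n)$. So for some outcome we can delete all invalid gadgets and all gadgets involved in a clash, leaving at least $\rho n$ gadgets that absorb each pair, where $\rho=\beta\alpha'/4$. In each remaining gadget, send the center of $L_i$ to $v_i$. Together with the links, this defines a partial copy $\psi$ on a set $P$ of at most $\alpha n$ positions.

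Let $\varphi$ extend $\psi$ and miss a vertex $u$. As $\varphi$ is injective on $P$, some $y\notin P$ shares its image with another position. Let $C$ be the set of candidates for $y$, given the images of all its neighbors. None of these neighbors is a center. Take an unused gadget that absorbs $(u,C)$, move the center of $L_i$ from $v_i$ to $v_{i-1}$ for $i\le\ell$, and move $y$ to $v_\ell$. The result is a homomorphism that is still injective on $P$. Its image has gained $u$ and lost nothing. After at most $\rho n$ such steps it is a bijection.
\end{proof}

\subsection{Sequences that are not linked}
In this subsection $s=n/r$, and random colors are independent and uniform.

\begin{lemma}\label{structure}
Let $T$ be a tournament of order $r\ge2$, and suppose that $|F_c^\pm(v)|\le s+o(n)$ for all $c,v$. Let $Z,Z'$ partition $V$ into linear sets. Suppose that, for each center in $T$, a random link of $T$ is fitted by both a random $u\in Z$ and a random $v\in Z'$ with probability $o(1)$.

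Then, along a subsequence, $\{Z,Z'\}$ has a refinement into $r$ parts $A_i$ of size $s+o(n)$ with the following property. For almost every color $c$ there is a permutation $\pi_c$ such that, up to $o(n^2)$ exceptions, $c$ forbids exactly the pairs in $\bigcup_iA_i\times A_{\pi_c(i)}$. If $r\ge3$, then almost all $\pi_c$ equal one permutation $\pi$, and either $\pi$ is the identity, or $T$ is the cyclic triangle and $\pi$ is a $3$-cycle.
\end{lemma}

\begin{proof}
\emph{Step 1: frames.} Fix distinct positions $x,y$. A \emph{frame} consists of colors for all arcs except the one joining $x$ and $y$, and a homomorphism of $T-\{x,y\}$. The candidate sets $C_x,C_y$ of a frame have size at least $2s-o(n)$. Let $\eps\to0$ slowly, and call a frame \emph{mixed} if $A=C_x\cap Z$ and $A'=C_x\cap Z'$ both have at least $\eps n$ elements. Call a mixed frame \emph{good} if
\begin{equation}\label{tile}
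|C_y\setminus(F_{xy}(u)\cup F_{xy}(v))|=o(n)
\end{equation}
for almost all colors on the remaining arc and almost all $(u,v)\in A\times A'$. By the hypothesis and Markov's inequality, the mixed frames that are not good have density $o(1)$ among all choices of colors and maps.

Fix a good frame. The sizes force the two sets $F_{xy}(u),F_{xy}(v)$ in \eqref{tile} to partition $C_y$ up to $o(n)$ vertices. So for almost every color, $C_y$ splits into sets $B,B'$ of size $s+o(n)$ such that $F_{xy}(u)\approx B$ for almost all $u\in A$, and $F_{xy}(v)\approx B'$ for almost all $v\in A'$. Counting the forbidden pairs from $B$ and $B'$ gives $|A|,|A'|\le s+o(n)$. Hence $A$ and $A'$ also have size $s+o(n)$. We call $A$ and $A'$ \emph{blocks}.

Any two blocks are either almost disjoint or almost equal. Indeed, if they are not almost disjoint, then for almost every color they have the same set $B$ up to $o(n)$ vertices, so their union has size at most $s+o(n)$.

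For any $u\in Z$, $v\in Z'$ and any colors, we can build a frame with $u,v\in C_x$ greedily and in any order, since each position has at most $r-1$ constraints. Suppose that $u$ and $v$ are uniform in given linear sets, the colors are random, and each image is uniform in a linear set of admissible choices. The resulting distribution has bounded density with respect to the uniform one. Under the uniform distribution, the probability that $u,v\in C_x$ while the frame is not mixed is $O(\eps)$. Therefore
\begin{equation}\label{goodframe}
\text{a frame built in this way is good with probability }1-o(1).
\end{equation}
In particular, no linear set is almost disjoint from all blocks. So there are $r$ almost disjoint blocks, and we adjust them to a partition $\mathcal P_{xy}$ of $V$ refining $\{Z,Z'\}$. For almost every color, the corresponding $r$ sets $B$ are almost disjoint, again by the degree bound. Exchanging the roles of $x$ and $y$ shows that they are the parts of $\mathcal P_{yx}$, up to $o(n)$ vertices. If $r=2$, both partitions equal $\{Z,Z'\}$ and we are done. Assume from now on that $r\ge3$.

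\emph{Step 2: the partitions agree.} Let $z$ be a third position. Take parts $A\subseteq Z$, $A'\subseteq Z'$ of $\mathcal P_{xy}$, and parts $\tilde A,\tilde A'$ of $\mathcal P_{xz}$ that meet them in linear sets. Let $A''$ be any other part of $\mathcal P_{xz}$. Build a frame as in \eqref{goodframe}, with $u\in A\cap\tilde A$ and $v\in A'\cap\tilde A'$, placing $z$ first in the part of $\mathcal P_{zx}$ that is forbidden to $A''$. With probability $1-o(1)$ we get $C_x\approx A\cup A'$, while $C_x$ is almost disjoint from $A''$. Thus $A\cup A'\approx\tilde A\cup\tilde A'$. Intersecting with $Z$ and $Z'$ shows that $\mathcal P_{xy}$ and $\mathcal P_{xz}$ agree up to $o(n)$ vertices.

By Step 1, $\mathcal P_{xy}$ is determined up to $o(n)$ vertices by the direction of the arc joining $x$ and $y$. Some position of $T$ has both an in-neighbor and an out-neighbor. So we may take all the partitions to be equal, and this defines the permutations $\pi_c$.

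\emph{Step 3: the permutations.} Given colors on $T$, let $\sigma_{xy}$ be the permutation of the parts induced by $F_{xy}$. It equals $\pi_c$ or $\pi_c^{-1}$, where $c$ is the color of the arc. In the frame from Step 2, we have $C_y\approx\sigma_{xy}(A)\cup\sigma_{xy}(A')$, and this set is almost disjoint from $\sigma_{zy}\sigma_{xz}(A'')$. So for almost all choices of colors, $h=\sigma_{yx}\sigma_{zy}\sigma_{xz}$ preserves every pair $\{A,A'\}$ with $A\subseteq Z$ and $A'\subseteq Z'$. One of $Z,Z'$ contains at least two parts. Intersecting two such pairs shows that $h$ fixes each part on the other side, and hence $h$ is the identity.

Varying one of the three colors now shows that almost all $\pi_c$ equal one permutation $\pi$. If $xyz$ is a transitive triangle then $h=\pi^{\pm1}$, and otherwise $h=\pi^{\pm3}$. Every tournament of order at least $4$ contains a transitive triangle, so the lemma follows.
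\end{proof}

\begin{corollary}\label{tight}
In an $r$-sequence, let $U\subseteq V$ have size $js+o(n)$ for an integer $j\ge1$, and let $T$ be a tournament of order $j+1$. Suppose that a uniform map $V(T)\to U$ with random colors is a homomorphism with probability $o(1)$. Then $U$ contains a hole along some subsequence.
\end{corollary}

\begin{proof}
If $j=1$, then $U$ is a hole. Otherwise restrict the system to $U$, and add a set $Z$ of $s$ new vertices that, in every color, is independent and is joined to all of $U$ in both directions. A link of $T$ fitted by a vertex of $Z$ lies in $U$. So Lemma~\ref{structure} applies to the new system, with $Z'=U$ and with $j+1$ in place of $r$. The permutation $\pi$ fixes the part $Z$, so it is the identity. Any other part is then a hole in $U$.
\end{proof}

\section{Rainbow almost cover}

\begin{lemma}[Almost Cover Lemma]\label{cover}
Consider an $r$-sequence that is patterned, or that has factor type and has no hole along any subsequence. There is $\alpha>0$ such that, for every $\rho>0$ and all large $n$, each partial copy on at most $\alpha n$ positions extends to a pattern and a homomorphism of $H$ missing at most $\rho n$ vertices.
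\end{lemma}

\begin{proof}
Suppose not. Then for each $L\in\mathbb N$ there is $\rho\le1/L$ such that, for arbitrarily large $n$, some partial copy $\psi$ on a set $P$ of at most $n/L$ positions has no such extension. For each $L$ take one such $n$, sufficiently large in terms of $L$ and $\rho$. Along this subsequence we have $L\to\infty$, $\rho\to0$ and $|P|=o(n)$.

\emph{Step 1: the process and its weights.} Put $\Lambda=\rho^{-4}$ and fix a proper $r$-coloring of the graph underlying $H$. Given weights $p\in[1,\Lambda]^V$, extend $\psi$ as follows. Complete the pattern, using $\chi$ if the sequence is patterned and a uniformly random injection into the unused colors otherwise. Give each position outside $P$ an independent uniform \emph{time} in $[L]$. Process these positions in order of time, breaking ties first by the proper coloring and then arbitrarily. Send each position to one of its candidates, chosen with probability proportional to $p$. This produces a homomorphism $\varphi$ of $H$.

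The \emph{load} $\lambda(v)=\E|\varphi^{-1}(v)|$ is continuous in $p$. Apply Brouwer's fixed point theorem to the map that replaces each $p(v)$ by the point of $[1,\Lambda]$ nearest to $p(v)+1-\lambda(v)$. We obtain weights with
\begin{equation}\label{fixed}
\lambda(v)>1\ \Longrightarrow\ p(v)=1,\qquad\qquad\lambda(v)<1\ \Longrightarrow\ p(v)=\Lambda .
\end{equation}

Once the times and the pattern are fixed, the process has the form required in Lemma~\ref{round}. The parents of a position are its earlier neighbors outside $P$, chains of parents have length at most $rL$, and so $K$ depends only on $r,L,\Lambda$. One change in the times or the pattern alters the conditional load of a vertex by $O_K(1/n)$. By Lemma~\ref{conc}, we can fix the times and the pattern so that every conditional load is within $\rho/12$ of $\lambda$. If $\sum_v|\lambda(v)-1|\le\rho n/4$, then Lemma~\ref{round}, applied with $\rho/3$ and $W=V\setminus\psi(P)$, would give the extension that we assumed not to exist. Since $\sum_v\lambda(v)=n$, we conclude that
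\begin{equation}\label{defect}
\sum_v(1-\lambda(v))^+=\sum_v(\lambda(v)-1)^+>\rho n/8 .
\end{equation}
From now on the times and the pattern are random again. Let $b(x)$ be the number of neighbors of $x$ that receive their images before $x$. If $x$ has degree $d$ and is neither in $P$ nor adjacent to $P$, then for $j\in[r]$,
\begin{equation}\label{back}
\PP[b(x)<j]=\min\{1,j/(d+1)\}+o(1)\ge j/r-o(1).
\end{equation}

\emph{Step 2: the heavy vertices.} At least $n/2r$ vertices have weight at most $\rho^{-2}$. Otherwise every candidate set would have weight at least $\rho^{-2}n/3r$, whereas $\{v:\lambda(v)>1\}$ has weight at most $n$ by \eqref{fixed}. As $\psi$ is injective, this would give $\sum_v(\lambda(v)-1)^+\le3r\rho^2n$, contrary to \eqref{defect}.

Let $p_0$ be the $\lceil n/2r\rceil$-th largest weight. By \eqref{fixed}, the set $\{v:p(v)>p_0\}$ has total load at most $n/2r$. A position with $b(x)=0$ lands in this set with probability at least $1-p_0n/p(V)$. So \eqref{back} with $j=1$ gives $p(V)\le3p_0n$. On the other hand, \eqref{fixed} and \eqref{defect} give $p(V)\ge\Lambda\rho n/8$. Hence $\rho^{-2}=o(p_0)$.

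Pass to a subsequence along which the distribution of $p(v)/p_0$, for uniform $v$, converges weakly. Let $\nu$ be the mass that the limit gives to $(0,\infty)$. We have shown that $1/2r\le\nu\le1-1/2r$. Choose $\theta\to0$ so slowly that $\theta^3p_0>1$ and both
\[
U=\{v:p(v)\ge\theta p_0\}\qquad\text{and}\qquad U^*=\{v:p(v)\ge\theta^3p_0\}
\]
have size $\nu n+o(n)$. These sets have the following properties.
\begin{enumerate}[(U1)]
\item The total load of $U^*$ is at most $\nu n+o(n)$.
\item A position with at least $\theta n$ candidates in $U$ lands in $U^*$ with probability at least $1-\theta$.
\item For every fixed $\eps>0$ there is $\eps'>0$ such that, for large $n$, all but $\eps n$ vertices of $U$ have weight at least $\eps'p_0$. Whenever such a vertex is a candidate, it is chosen with probability at least $\eps'/3n$.
\end{enumerate}

Let $j=\lceil\nu r\rceil$. A position with $b(x)<j$ has $\Omega(n)$ candidates in $U$. By \eqref{back} and (U2), these positions put a load of at least $jn/r-o(n)$ on $U^*$. Comparing with (U1), we see that $\nu=j/r$ with $1\le j\le r-1$, that almost all positions have degree $r-1$, and that
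\begin{equation}\label{nobonus}
\parbox{0.8\textwidth}{the expected number of positions with $b(x)\ge j$ that land in $U^*$, or that have at least $\theta n$ candidates in $U$, is $o(n)$.}
\end{equation}

\emph{Step 3: few stars map into $U$.} A \emph{star} is a position $x$ together with a set $J$ of $j$ of its neighbors. There are $\Theta(n)$ stars. We claim that, for a uniform star with random colors, a uniform map $J\cup\{x\}\to U$ is a homomorphism of $H[J\cup\{x\}]$ with probability $o(1)$.

Suppose that this fails along a subsequence, and take $\eps$ in (U3) small. Then with probability $\Omega(1)$ the map on $J$ is a homomorphism, uses only vertices of weight at least $\eps'p_0$, and leaves $x$ at least $\theta n$ candidates in $U$. Almost every star is disjoint from $P$ and has no neighbor in $P$, and the colors that the process gives it are within $o(1)$ of random in total variation. With probability $\Omega(1)$, the positions of $J$ and then $x$ are processed before all their other neighbors. In that case $b(x)=j$, and each of the maps on $J$ just described occurs with probability at least $(\eps'/3n)^j$. This contradicts \eqref{nobonus} and proves the claim.

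If the sequence has factor type, then almost every star spans a tournament. By the claim and Corollary~\ref{tight}, some subsequence has a hole, a contradiction.

\emph{Step 4: the patterned case.} Here $\Omega(n)$ positions $x$ have degree $r-1$ and have two non-adjacent neighbors $y,y'$. If $j\ge2$, choose $J\supseteq\{y,y'\}$ and map $J\cup\{x\}$ greedily into $U$, with $y,y'$ last. Each position has at most $j-1$ constraints, so there are $\Omega(n^{j+1})$ homomorphisms. This contradicts Step 3.

So $j=1$, and Step 3 says that the colors of almost all arcs forbid almost all of $U\times U$. By the degree bound, they forbid only $o(n^2)$ pairs between $U$ and its complement. Thus there are $\delta=o(1)$ and $\Omega(n)$ of the paths $yxy'$, each disjoint from $P$ and without neighbors in $P$, such that
\begin{itemize}
\item all but $\delta n$ vertices $v\in U$ satisfy $|F_{yx}(v)\setminus U|\le\delta n$, and
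\item the set $Q=\{w\notin U:|F_{xy'}(w)\cap U|>|U|/2\}$ has at most $\delta n$ elements.
\end{itemize}
By (U3), with probability $\Omega(1)$ the positions $y,x,y'$ are processed in this order before all their other neighbors, and $|F_{yx}(\varphi(y))\setminus U|\le\delta n$. Call the path \emph{active} in this event. Then $b(x)=b(y')=1$. Let $S$ consist of $\sqrt\delta n$ heaviest vertices of $V\setminus U$, and let $S'=\{v\in S:p(v)>1\}$. We count the active paths according to $\varphi(x)$.
\begin{itemize}
\item Those with $\varphi(x)\in U\cup S'$ have expected number $o(n)$, by \eqref{nobonus} and \eqref{fixed}.
\item No vertex of $Q\setminus S'$ is heavier than any vertex of $S$, and $x$ has at least $(\sqrt\delta-\delta)n$ candidates in $S$. So $\varphi(x)\in Q\setminus S'$ has conditional probability $o(1)$.
\item If $\varphi(x)\notin U\cup Q$, then $y'$ has at least $|U|/2$ candidates in $U$. These paths have expected number $o(n)$ by \eqref{nobonus}.
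\end{itemize}
So the expected number of active paths is both $\Omega(n)$ and $o(n)$, a contradiction.
\end{proof}

\section{The proofs of Theorems \ref{general} and \ref{pattern}}

\begin{proof}[Proof of Theorem~\ref{general}]
In (i) the sequence is linked by Claim~\ref{patlinked}. Suppose that in (ii) it is not. Pass to a subsequence with a partition $Z,Z'$ witnessing this, along which the proportion of cliques of each isomorphism type converges. Lemma~\ref{structure} applies to every type with a positive limit. If $r=2$, it gives (E2). If $r\ge3$, it gives (E1) or (E3). So the sequence is linked in (ii) as well.

Take $\alpha$ from Lemma~\ref{cover}, and then $\rho$ and $\psi$ from Lemma~\ref{absorb}. The former lemma extends $\psi$ to a homomorphism missing at most $\rho n$ vertices, and the latter turns it into a copy.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pattern}]
Counterexamples with $\eps\to0$ and $n\to\infty$ would form a patterned $t$-sequence, contradicting Theorem~\ref{general}(i).
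\end{proof}

\section{The proof of Theorem \ref{main}}

Suppose that there is a sequence of counterexamples with $n\to\infty$. In this section $s=\lfloor(n+1)/t\rfloor$, so that
\begin{equation}\label{exact}
n\ge ts-1\qquad\text{and}\qquad|F_c^\pm(v)|\le s\quad\text{for all }c,v.
\end{equation}
By Theorem~\ref{general}(i), this $t$-sequence has factor type. In particular $m\ge3s-o(n)$. Let $k\le t-1$ be the largest number such that some subsequence has $k$ disjoint holes $V_1,\dots,V_k$, and pass to that subsequence. If $k=0$, then Theorem~\ref{general}(ii) gives a subsequence satisfying (E3), which we treat in Section~\ref{cyclic}. Until then we assume that $k\ge1$.

\subsection{Preparing the partition}\label{prepare}
Put $R=V\setminus\bigcup_aV_a$ and $r=t-k$. The sets $V_1,\dots,V_k,R$ are the \emph{parts}. Their \emph{capacities} are $j(V_a)=1$ and $j(R)=r$, so each part $U$ has size $j(U)s+o(n)$. By \eqref{exact} and the definition of a hole, only $o(n^3)$ forbidden triples have their two vertices in different parts. If $r\ge2$, then $R$ contains no hole along any subsequence.

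Label the set $F_c^+(v)$ by the part that contains more than $2s/3$ of its elements, or by $0$ if there is none. The \emph{out-label} of $v$ is a most frequent label among the sets $F_c^+(v)$, and the \emph{out-colors} of $v$ are the $\Omega(n)$ colors giving this label. Define the \emph{in-label} and \emph{in-colors} similarly. A vertex is \emph{tied} to a part $U$ if both its labels are $U$, and is \emph{loose} if it is tied to no part. Replace each $V_a$ by the set of vertices tied to it, and let $R$ be the rest. This moves $o(n)$ vertices. For an out-color $c$ of $v$ and a part $U$ other than the out-label of $v$, we now have
\begin{equation}\label{label}
|F_c^+(v)\cap U|\le
\begin{cases}
s/3+o(n)&\text{if the out-label is a part,}\\
2s/3+o(n)&\text{if the out-label is }0.
\end{cases}
\end{equation}
The same holds for in-colors.

If $r=2$ and the system induced on $R$ satisfies (E2) along a subsequence, pass to this subsequence and call this the \emph{split case}. Write $R=A_0\cup A_1$, and declare the $o(n)$ unclassified colors to be even. We may assume that the proportion of odd colors tends to a limit $\xi$. We have $\xi<1$, since $A_0$ is not a hole. If $\xi=0$, we move $o(n)$ vertices between $A_0$ and $A_1$ so that
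\begin{equation}\label{side}
\text{each $v\in A_i$ has at least $s/3$ out-neighbors in $A_i$ in at least half of its out-colors.}
\end{equation}
This is possible because almost every vertex already has this property with room to spare, and every vertex has at least $s/2-o(n)$ out-neighbors in one of $A_0,A_1$ in each color.

Call a forbidden triple \emph{unexpected} if its vertices lie in different parts. In the split case, also call it unexpected if it has an even color and lies inside one $A_i$, or has an odd color and joins $A_0$ and $A_1$. There are $o(n^3)$ unexpected triples. Let $\eps\to0$ slowly. A vertex or color is \emph{typical} if it lies in at most $\eps^2n^2$ unexpected triples, and a color \emph{suits} a vertex if they lie together in at most $\eps n$ of them. Almost all vertices and colors are typical, and each typical vertex is suited by almost all colors.

\subsection{Embedding single cliques}
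An embedded clique is \emph{balanced} if it has $j(U)$ vertices in each part $U$. It has \emph{type $(U,U')$} if it has one vertex more than this in $U$, one fewer in $U'$, and the balanced number in all other parts.

\begin{claim}\label{ops}
Suppose that $o(n)$ vertices and colors have been used or reserved. Any clique of $H$ has a rainbow copy of each of the following kinds, in which all vertices and colors other than the specified ones are typical, unused and unreserved.
\begin{enumerate}[\rm(O1)]
\item A balanced copy containing a given vertex $v$. If $v$ is loose, also a copy of type $(R,V_a)$ containing $v$, for any $a$.
\item A copy of type $(U,U')$ containing a given arc of a given color, where both ends are tied to a part $U$ of capacity $1$, and $U'\neq U$ is arbitrary.
\item A balanced copy using a given color.
\item If $r\ge2$, a copy of type $(R,V_a)$, for any $a$.
\end{enumerate}
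\end{claim}

\begin{proof}
We assign the positions to parts and embed them one at a time, starting with the specified vertices. The arcs from a specified vertex to later positions get its out-colors or in-colors, according to their direction. Every other vertex is chosen typical, and its arcs to later positions get colors that suit it. A position in $U$ that follows $h$ unspecified vertices in $U$ then has at least
\begin{equation}\label{choices}
(j(U)-h)s-d-o(n)
\end{equation}
choices, where $d$ is the number of vertices of $U$ excluded by the specified vertices. It suffices to check that \eqref{choices} is linear.

In (O1) we have $d\le s$. So we need only consider the last position in a part $U$ that receives $j(U)$ unspecified vertices. If $v$ is tied to a part, then $U$ is a different part and \eqref{label} applies. If $v$ is loose, place it at a position that has both an in-neighbor and an out-neighbor, which exists as $t\ge3$. If the out-label of $v$ is such a part $U$, let an in-neighbor be the last position in it. If the in-label is such a part, let an out-neighbor be the last position in it. The two labels are not the same part, so these demands are compatible. Now \eqref{label} gives $d\le2s/3+o(n)$ at every position in question.

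In (O2) all further positions lie outside $U$, so $d\le2s/3+o(n)$ by \eqref{label}.

For (O3), take a typical $u\in V_1$. In the given color it has at least $n-2s-o(n)=\Omega(n)$ out-neighbors outside $V_1$. Start with $u$ and a typical one of these, and continue with $d=0$.

For (O4), take any $r+1$ positions of the clique. Since $R$ contains no hole, Corollary~\ref{tight} shows that a random map of these positions into $R$, with random colors, is a homomorphism with probability $\Omega(1)$. Choose one whose vertices and colors are distinct, typical and available, and continue in the holes other than $V_a$ with $d=0$.
\end{proof}

\subsection{Balancing and completing the copy}\label{balance}
By Theorem~\ref{HS} and \eqref{exact}, $H$ has a proper $t$-coloring whose classes have size $s$ or $s+1$, except for one class of size $s-1$ when $n=ts-1$. Assign $j(U)$ classes to each part $U$, and let $X_U$ be their union. A class of size $s-1$ goes to $R$ if $r\ge2$, and to a smallest part if $r=1$. In the latter case that part has at most $s-1$ vertices.

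If $r\ge2$, we make two adjustments. While some position of $X_R$ has no neighbor in some $X_{V_a}$, move it there. This affects no clique, and in the end $H_R=H[X_R]$ has maximum degree at most $r-1$. If $r=3$, then $t\ge4$, and we permute the assignment within each clique so that its three positions in $X_R$ form a transitive triangle.

The \emph{excesses} $q(U)=|U|-|X_U|$ are $o(n)$ and sum to zero. Embedding and deleting a clique of type $(U,U')$ lowers $q(U)$ by one and raises $q(U')$ by one.

Let $U$ have capacity $1$ and positive excess. Our assignment ensures that $|X_U|\ge s$. Let $U^\circ$ be the set of vertices tied to $U$, so that $U^\circ=U$ unless $U=R$, and put $q^\circ=\max\{0,|U^\circ|-|X_U|\}$. By \eqref{exact}, every vertex of $U^\circ$ has at least $q^\circ$ out-neighbors in $U^\circ$ in every color.

We claim that $U^\circ$ contains a rainbow matching of $q^\circ$ arcs avoiding any given $o(n)$ colors. Suppose that a largest such matching $M$ is smaller. Take two uncovered vertices $u,u'\in U^\circ$ and two available colors $c,c'$. The out-neighbors in $U^\circ$ of $u$ in $D_c$, and of $u'$ in $D_{c'}$, are all covered by $M$. Their numbers add up to more than $2|M|$. So the ends $w,w'$ of some arc of $M$ satisfy $uw\in D_c$ and $u'w'\in D_{c'}$, and we can enlarge $M$. This proves the claim. Choose these matchings with disjoint color sets and reserve them.

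If $r=1$, apply (O2) to each reserved arc. If moreover $q(R)>0$, apply the second form of (O1) to $q(R)-q^\circ$ loose vertices, where $q^\circ$ refers to $R$; there are at least that many. Each time, let the second entry of the type be a part with negative excess. If $r\ge2$, apply (O2) with $U'=R$ to each reserved arc, and then apply (O4) until no hole has negative excess. In both cases all excesses are now zero.

Finally, use balanced cliques from (O1) and (O3) to cover the remaining atypical vertices and colors. We have embedded $o(n)$ cliques in total. Delete their positions, vertices and colors. All remaining vertices and colors are typical, and $|X_U|=|U|$ for every part.

It now suffices to find a rainbow copy of $H_R$ on $R$. Indeed, we can then map $X_{V_1},\dots,X_{V_k}$ onto $V_1,\dots,V_k$ in turn by Lemma~\ref{ext}, each time taking $\mathcal C$ to be the set of all unused colors.

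If $r=1$, then $H_R$ has no arcs. If $r\ge2$ and we are not in the split case, then $H_R$ and the system induced on $R$ form an $r$-sequence of factor type. By our choices, none of its subsequences satisfies (E1), (E2) or (E3). So Theorem~\ref{general}(ii) gives the copy.

In the split case, $H_R$ consists of a matching with $s+o(n)$ arcs and $o(n)$ isolated positions. Embed the isolated positions, and let $a_i$ be the number of vertices left in $A_i$. Then $a_0\equiv a_1\pmod2$. Suppose that $\xi>0$, and choose an integer $g=\xi s+O(1)$ of the same parity as $a_0$. We place $g$ arcs between $A_0$ and $A_1$ using odd colors, and $(a_i-g)/2$ arcs inside each $A_i$ using even colors. There are enough colors of both kinds, since $m\ge3s-o(n)$. Each of the three groups of arcs is linear, so we can embed its tails arbitrarily and its heads by Lemma~\ref{ext}. If $\xi=0$, the same argument works with $g=0$, provided that $a_0$ is even.

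\subsection{The parity condition}
We show that $a_0$ can be made even in the split case with $\xi=0$. If $H_R$ has an isolated position, we put it in $A_0$ or $A_1$ as required. So assume that it has none; then $|X_R|$ is even. All sizes below refer to the time before any clique was deleted.

A \emph{switch} is a clique that can be embedded in two ways, with the same number of vertices in each part and the same atypical vertices and colors, but with numbers of vertices in $A_0$ of different parity. It suffices to include a switch among the cliques of Section~\ref{balance}. We then reserve its specified vertices and colors at the start, and embed it last.

\emph{Case 1: $|V_a|>s$ for some $a$.} Then $V_a$ contains an arc of every color, so we may insist on a nonempty reserved matching in $V_a$. An additional arc is compensated by one more application of (O4). The resulting clique of type $(V_a,R)$ has one vertex in $R$. Since $d\le2s/3+o(n)$ there, this vertex can be chosen in either $A_0$ or $A_1$.

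\emph{Case 2: $q(V_a)<0$ for some $a$.} Then (O4) is applied. Using even colors, we can put its three vertices in $R$ all in $A_0$ or all in $A_1$.

\emph{Case 3: there is a loose vertex $v$.} Cover $v$ by a balanced clique as in (O1), and let $y$ be the other position in $R$. If both labels of $v$ are holes, any choice of $y$ will do. If only the out-label is a hole, the construction constrains only one in-neighbor, and we let $y$ be an out-neighbor. If only the in-label is a hole, we argue symmetrically. If neither is a hole, then one label is $0$, and we let $y$ be a neighbor in that direction. In all cases \eqref{label} gives $d\le2s/3+o(n)$ at $y$, so $y$ can go to either $A_0$ or $A_1$.

\emph{Case 4: none of the above.} Then $|V_a|=|X_{V_a}|=s$ for all $a$, and every vertex of $R$ is tied to $R$. By \eqref{exact}, $|R|=|X_R|\ge2s-1$. So one of the two sets, say $A_1$, has at least $s$ vertices. Take a typical $u\in A_0$ and a typical color $c$. The set $F_c^+(u)$ has at most $s$ elements and contains $u$, so $uv\in D_c$ for some $v\in A_1$. By \eqref{label}, this arc extends to a balanced clique, which has one vertex in $A_0$. By \eqref{side}, $v$ also lies in a balanced clique with no vertex in $A_0$.

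Each case provides a switch. This completes the proof for $k\ge1$.

\subsection{The cyclic configuration}\label{cyclic}
Finally, let $t=3$ and suppose that (E3) holds. Now call a forbidden triple unexpected unless it goes from some $A_i$ to $A_{i+1}$. By \eqref{exact} there are $o(n^3)$ of these, and we define the terms \emph{typical} and \emph{suits} as in Section~\ref{prepare}. If $z\in\{y,y-1\}$, then from any linear subset of $A_y$ to any linear subset of $A_z$ there is an arc whose ends and color are typical and avoid any given $o(n)$ vertices and colors.

The \emph{weight} of a triangle is the sum in $\mathbb Z_3$ of the indices of the sets containing its vertices. We look for a cyclic triangle that can be embedded with any of the three weights, always using the same atypical vertices and colors.

For every vertex $w$ and color $c$, at most one of the sets $A_i$ contains fewer than $s/3$ out-neighbors of $w$ in $D_c$. So we can choose $\ell^+(w,c)\in\mathbb Z_3$ such that $w$ has at least $s/3$ out-neighbors in $A_y$ for each $y\ne\ell^+(w,c)+1$. Similarly, choose $\ell^-(w,c)$ such that $w$ has at least $s/3$ in-neighbors in $A_z$ for each $z\neq\ell^-(w,c)-1$.

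Suppose that $\ell^+(w,c)\ne\ell^-(w,c')$ for some $w$ and some $c\ne c'$. Shifting the indices, we may assume that $\ell^+(w,c)=0$. Consider triangles $w\to A_y\to A_z\to w$ whose first and last arcs have colors $c$ and $c'$. The pairs $(y,z)=(0,2)$ and $(2,2)$ are available, and so is one of $(0,0)$ and $(2,1)$. These give all three weights.

Otherwise all the values $\ell^\pm(w,c)$ at each vertex $w$ equal a single value $\ell(w)$. Almost all $w\in A_i$ have $\ell(w)=i$, so we may replace $A_i$ by $\{w:\ell(w)=i\}$, and we define typicality with respect to the new sets. As $n\ge3s-1$, one of them, say $A_1$, has at least $s$ vertices. Take a typical $u\in A_0$ and a typical color $c$. Since $u\in F_c^+(u)$, there is $w\in A_1$ with $uw\in D_c$. In every color, $w$ has $\Omega(n)$ out-neighbors in each of $A_0$ and $A_1$. In a color that suits $u$, almost all of these are in-neighbors of $u$. This gives triangles of weights $1$ and $2$. As $\ell(w)=1$, the vertex $w$ also lies in a triangle inside $A_1$, of weight $0$.

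In either case, reserve the vertices and colors that specify this flexible triangle. Greedily embed the $o(n)$ positions of $H$ outside cyclic triangles, and then $o(n)$ triangles that cover all remaining unreserved atypical vertices and colors. This is possible because every position has at least $s-o(n)$ candidates, whatever colors are used. Next embed the flexible triangle so that the numbers $a_i$ of unused vertices in $A_i$ satisfy $a_1+2a_2\equiv0\pmod 3$. Since $3\mid a_0+a_1+a_2$, the three numbers are congruent modulo $3$. After embedding at most two triangles $A_0\to A_2\to A_1\to A_0$, they are all divisible by $3$.

Assign $a_i/3$ of the remaining triangles to each $A_i$, and split the unused part of $A_i$ into three equal sets. Embed one position of each of these triangles arbitrarily in the first set, and embed the other two by two applications of Lemma~\ref{ext}. This gives a rainbow copy of $H$. So there is no sequence of counterexamples, and Theorem~\ref{main} follows.\qed

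\section{Concluding remarks}\label{remarks}

The colors in Theorem~\ref{main} cannot be prescribed. Let $n=4s$ with $3\mid s$, and let $H$ be a $K_4$-factor. We use a standard graph without an independent transversal. Let $G$ be the complement of three disjoint complete bipartite graphs with sides $X_i,Y_i$ of size $2s/3$. Form $V_1,V_2$ by adding half of $X_3$ to each of $X_1,Y_1$, and form $V_3,V_4$ by adding half of $Y_3$ to each of $X_2,Y_2$. A clique of $G$ that meets all four sets $V_a$ would meet both $X_3$ and $Y_3$, which is impossible. Now prescribe $G$ on the edges of one clique of $H$, and the complete $4$-partite graph with parts $V_a$ on all other edges. Both graphs have minimum degree at least $3n/4$. But the other $s-1$ cliques leave one vertex in each $V_a$, so no copy of $H$ has this pattern. It is natural to ask whether a constant increase in the degree removes all such obstructions.

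\begin{conjecture}
For every $t$ there is $C$ such that the conclusion of Theorem~\ref{pattern} holds for every $n$-vertex oriented graph $H$ of maximum degree at most $t-1$, provided that $\delta^0(D_e)\ge(1-1/t)n+C$ for all $e$.
\end{conjecture}

Our argument needs $t$ to be fixed and gives no useful bound on $n_0$. Proving Theorem~\ref{main} for all $n$ would settle both Conjecture~\ref{conj} and the Bollob\'as--Eldridge--Catlin conjecture in full.

\appendix
\section{The postponed proofs}

\begin{proof}[Proof of Lemma~\ref{round}]
Take an integer $B$ with $1/n\ll1/B\ll\rho,1/K$. We split $X$ into batches, give each batch its own set of vertices, and then map each batch by a random matching. Let $\mu_x$ be the distribution of $\varphi(x)$, and let $A(x)$ consist of $x$ and its ancestors.

\emph{The batches.} Join two elements of $X$ if they lie in a common set $A(z)$, and properly color this graph with $(K+1)^2$ colors. Give each element an independent uniform label in $[B]$. Partition $X$ into $b=(K+1)^3B$ possibly empty batches $X_i$, according to the number of ancestors, the color and the label. Order the batches by the number of ancestors. Then parents lie in earlier batches, and the elements of each $A(x)$ lie in distinct batches.

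Call an ordered pair $(x,x')$ in one batch \emph{dependent} if $x=x'$, or if some batch contains both an ancestor of $x$ and an ancestor of $x'$. The expected number of dependent pairs is at most $K^2n^2/B^2+O(n)$. Fix the labels so that there are at most $2K^2n^2/B^2$ of them and each batch has size at most $2n/B$.

\emph{The vertex sets.} Independently put each $v\in V$ into one of $b$ sets $V_i$, choosing $i$ with probability
\[
\pi_i(v)=\frac{\rho/b+\sum_{x\in X_i}\mu_x(v)}{\rho+\lambda(v)}\ge\frac{\rho}{(K+1)b}.
\]
For $x\in X_i$, let $p'_x$ be the normalization of $v\mapsto p_x(v)\mathbf 1[v\in V_i]/\pi_i(v)$. By Lemma~\ref{conc}, with high probability $|V_i|\le4n/(\rho B)$ for all $i$, and all the $n^{O(1)}$ normalizing constants are $1+o(1)$.

Let $\mu'_x$ be the distribution of the image of $x$ in the process that uses $p'$ in place of $p$. For $x\in X_i$ and $v\in V_i$, we then have $\mu'_x(v)=(1+o(1))Y_{x,v}/\pi_i(v)$, where
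\[
Y_{x,v}=\sum_hp_x(v\mid h)\prod_{y}p_y(h(y)\mid h)\,\frac{\mathbf 1[h(y)\in V_{i(y)}]}{\pi_{i(y)}(h(y))}.
\]
Here $y$ runs over the ancestors of $x$, the index of its batch is $i(y)$, and $h$ runs over all maps from the ancestors to $V$. The non-injective maps contribute $O(n^{-2})$, so $\E Y_{x,v}=\mu_x(v)+O(n^{-2})$. Moving one vertex to another set $V_i$ changes $Y_{x,v}$ by $O(n^{-2})$. By Lemma~\ref{conc}, we can fix the sets $V_i$ so that, in addition, $Y_{x,v}=\mu_x(v)+o(1/n)$ for all $x,v$. Hence
\begin{equation}\label{newload}
\sum_{x\in X_i}\mu'_x(v)\le\lambda(v)+\rho+o(1)\qquad(v\in V_i).
\end{equation}

\emph{The matchings.} Map the batches in order. When we reach $X_i$, the distributions $p'_x$ for $x\in X_i$ are known. For $v\in V_i$ put $M(v)=\sum_{x\in X_i}p'_x(v)$. The matrix with entries $p'_x(v)/\max\{1,M(v)\}$ has row and column sums at most $1$. By Birkhoff's theorem, it is the expectation of a random matching between $X_i$ and $V_i$. Use this matching, and map each unmatched $x$ according to the remaining mass of $p'_x$. Conditionally on the earlier batches, the image of each $x\in X_i$ has distribution exactly $p'_x$, and each $v\in V_i$ is covered with probability at least $\min\{1,M(v)\}$. Every outcome has positive probability in the original process.

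On any set that is closed under taking parents and meets each batch at most once, the images have the same joint distribution as in the process that uses $p'$. So $\E M(v)$ is the left side of \eqref{newload}. Moreover, for $x,x'\in X_i$, the variables $p'_x(v)$ and $p'_{x'}(v)$ are independent unless $(x,x')$ is a dependent pair. As $p'_x(v)=O_{K,\rho}(B/n)$, we get
\[
\sum_{v\in V}\operatorname{Var}M(v)\le\frac{4n}{\rho B}\cdot\frac{2K^2n^2}{B^2}\cdot O_{K,\rho}\Big(\frac{B^2}{n^2}\Big)=O_{K,\rho}\Big(\frac nB\Big).
\]
By Cauchy--Schwarz, $\E\sum_v|M(v)-\E M(v)|\le\rho n/2$. Since $\sum_vM(v)=|X|=|W|$, the expected number of uncovered vertices of $W$ is at most
\[
\E\sum_{v}(\mathbf 1_W(v)-M(v))^+=\E\sum_v(M(v)-\mathbf 1_W(v))^+\le\frac{\rho n}2+\sum_v|\lambda(v)-\mathbf 1_W(v)|+\rho n+o(n)\le3\rho n.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{ext}]
Let $\eps\to0$ slowly, and call $(c,w')\in\mathcal C\times W'$ \emph{heavy} if it lies in more than $\eps n$ bad triples. Each color and each vertex of $W'$ lies in $o(n)$ heavy pairs. Add dummy arcs, on which nothing is required, until there are $|\mathcal C|$ arcs to color. Assign the colors by a uniformly random bijection. With high probability, only $o(n)$ arcs have a color that forms a heavy pair with their embedded end. By Lemma~\ref{conc}, with high probability each $w\in W$ forms a bad triple with the color and embedded end of only $o(n)$ arcs. Fix such an assignment.

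Treat the arcs with heavy pairs one at a time. Exchange the color of each with that of another arc, so that neither has a heavy pair afterwards. Only $o(n)$ partners are excluded, so this is possible, and $o(n)$ colors move in total. Now each position of $X$ has all but $o(n)$ vertices of $W$ as candidates, and each vertex of $W$ is a candidate for all but $o(n)$ positions of $X$. Hall's theorem gives the required bijection.
\end{proof}

\end{document}
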